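\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\allowdisplaybreaks[1]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\calK}{\mathcal K}
\newcommand{\calS}{\mathcal S}
\newcommand{\calC}{\mathcal C}
\newcommand{\Dirac}{\boldsymbol\delta}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Supercritical Gelfand problem in planar domains]{Infinite towers of bubbles and singular solutions for the supercritical Gelfand problem in planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

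\begin{abstract}
We describe the unbounded sequences of positive solutions to the Dirichlet problem for $-\Delta u=\la f(u)$ in an arbitrary smooth bounded planar domain, when $f$ grows like $e^{u^p}$ with $p>2$ or like an iterated exponential. No symmetry and no energy bound are assumed. Along a subsequence, either the solutions diverge at every interior point, which is impossible in a simply connected domain, or they converge in $H_0^1$ to a solution with finitely many singular points. At each of these points they develop an infinite tower of singular Liouville bubbles, whose exponents depend only on the growth of $f$. Consequently, every smooth bounded simply connected domain carries a singular solution, and in every smooth bounded domain the solutions with bounded Morse index are uniformly bounded.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}
\label{sec:intro}
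This article deals with the large solutions to the Gelfand problem
\begin{equation}
\label{eq:pb}
\left\{
\begin{aligned}
-\Delta u&=\la f(u),\quad u>0&&\mbox{in }\Omega\\
u&=0&&\mbox{on }\partial\Omega,
\end{aligned}
\right.
\end{equation}
where $\Omega\subset\rr^2$ is a smooth bounded domain, $\la>0$, and $f$ grows faster than the Trudinger--Moser inequality allows. The model cases are $f(u)=e^{u^p}$ with $p>2$ and $f(u)=e^{e^u}$.

Problem~\eqref{eq:pb} originates in the theory of thermal ignition \cite{Gelfand}. For $f(u)=e^u$ in a ball of $\rr^N$, $3\le N\le9$, Joseph and Lundgren \cite{JL} showed that the large solutions approach a singular solution along a curve which turns infinitely many times. In convex domains of these dimensions, the divergence of the Morse index along large solutions is due to Dancer \cite{Dancer} and to Figalli and Zhang \cite{FZ}.

In the plane $e^u$ is subcritical and the picture is different. Along large solutions $\la\to0$, and blow-up occurs either at finitely many points or everywhere \cite{BM,NS}. For the critical nonlinearity $ue^{u^2}$, blow-up with bounded energy was analyzed by Druet \cite{Druet} and by Druet and Thizy \cite{DT}. The energy bound was proved for the disc in \cite{MM}, and recently for simply connected domains in \cite{CLPZ,HWZ}.

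The supercritical planar case is well understood when $\Omega$ is a disc, so that \eqref{eq:pb} is an ordinary differential equation. After the work of Atkinson and Peletier \cite{AP}, McLeod and McLeod \cite{McLeod} observed heuristically that large solutions perform a ``bouncing process''. Naimen \cite{Naimen,NaimenII} proved that they contain an infinite sequence of bubbles. Radial singular solutions and the oscillation of the bifurcation curve are studied in \cite{FIRT,KK,Kumagai1,Naimen}.

For other domains we know of two results. Kumagai \cite{Kumagai2} proved, for a class of rapidly growing nonlinearities on convex domains, that solutions with bounded Morse index are uniformly bounded. Del Pino, Guerra and Musso \cite{DGM} constructed towers of $k$ bubbles for $p=2+\eps$, $\eps\to0$, in domains with two reflection symmetries. To our knowledge, for a fixed supercritical $f$ two basic questions have remained open, even in convex domains: \emph{how do large solutions blow up, and does a singular solution exist?}

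We answer the first question in every domain, and the second in every simply connected domain. We assume that
\begin{equation}
\label{f1}
f\in C^1([0,+\infty))\mbox{ is nondecreasing},\qquad \inf_{t>0}\frac{f(t)}t>0,
\end{equation}
and that there is a function $g$, of class $C^2$ near $+\infty$, with $g'>0$, $g(t)\to+\infty$ and
\begin{equation}
\label{f2}
\lim_{t\to+\infty}\frac{f'(t)}{f(t)g'(t)}=1,\qquad
\lim_{t\to+\infty}\frac{g(t)g''(t)}{g'(t)^2}=q\in\Big(\frac12,1\Big].
\end{equation}
For $e^{t^p}$ and $te^{t^p}$ we take $g(t)=t^p$. Then $q=1-1/p$, and \eqref{f2} means exactly $p>2$. For iterated exponentials $q=1$.

The bubbles are described by the densities
\begin{equation}
\label{def:V}
V_\de^\al(y)=\frac{2\al^2\de^\al|y|^{\al-2}}{(\de^\al+|y|^\al)^2},\qquad \al,\de>0.
\end{equation}
Denoting by $\Dirac_\xi$ the Dirac mass at $\xi$, they satisfy
\begin{equation}
\label{eq:V}
-\Delta\ln V_\de^\al=V_\de^\al+2\pi(2-\al)\Dirac_0,\qquad\int_{\rr^2}V_\de^\al=4\pi\al.
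\end{equation}
We set $\al_1=2$, $t_1=1$, and we define $\vartheta_j\in(0,1)$, $\al_{j+1}$ and $t_{j+1}$ recursively by
\begin{equation}
\label{def:rec}
(2+\al_j)(1-\vartheta_j)=2\int_{\vartheta_j}^1\frac{dt}{t^q},\qquad
\al_{j+1}=2-(2+\al_j)\vartheta_j^q,\qquad t_{j+1}=\vartheta_jt_j.
\end{equation}
We check in Section~\ref{sec:param} that this is well defined and that $\al_j$ decreases strictly to $0$. For $q=1-1/p$, \eqref{def:rec} is the recursion found for the disc in \cite{McLeod,Naimen}.

\begin{thm}
\label{thm:main}
Assume \eqref{f1}--\eqref{f2}. Let $(\la_n,u_n)$ be solutions to \eqref{eq:pb} with $\|u_n\|_\infty\to+\infty$. Up to a subsequence, one of the following alternatives holds.

\smallskip\noindent
{\rm(A)} $\Omega$ is not simply connected, $\la_n\to0$, and $u_n\to+\infty$ locally uniformly in $\Omega$.

\smallskip\noindent
{\rm(B)} $\la_n\to\la_*\in(0,+\infty)$, and there is a finite nonempty set $\calS\subset\Omega$ with the following properties.
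\begin{enumerate}
\item[(i)] $u_n\to u_*$ in $H_0^1(\Omega)$ and in $C^2_{\rm loc}(\overline\Omega\setminus\calS)$, and $f(u_n)\to f(u_*)$ in $L^1(\Omega)$. In particular $-\Delta u_*=\la_*f(u_*)$ in $\mathcal D'(\Omega)$. For every $a\in\calS$,
\begin{equation}
\label{eq:sing}
\ln f(u_*(x))=(2+o(1))\ln\frac1{|x-a|}\qquad\mbox{as }x\to a.
\end{equation}
\item[(ii)] For every $a\in\calS$ there are local maximum points $x_n\to a$ of $u_n$, with $\ga_n=u_n(x_n)\to+\infty$, and scales $\de_{j,n}\to0$, such that for every $j\ge1$
\begin{equation}
\label{eq:tower}
\frac{\ln\de_{j,n}^{-2}}{g(\ga_n)}\to t_j,\qquad
\de_{j,n}^2\,\la_nf'\big(u_n(x_n+\de_{j,n}y)\big)\to V_1^{\al_j}(y)
\end{equation}
locally uniformly in $\rr^2\setminus\{0\}$. Moreover,
\begin{equation}
\label{eq:masses}
g'(\ga_n)\int_{A_{j,n}}\la_nf(u_n)\to4\pi\al_jt_j^{-q},
\end{equation}
where $A_{j,n}=\{\sqrt{\de_{j-1,n}\de_{j,n}}\le|x-x_n|<\sqrt{\de_{j,n}\de_{j+1,n}}\}$ and $\de_{0,n}=0$.
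\end{enumerate}
\end{thm}

The limit in \eqref{eq:masses} is the contribution of the $j$-th bubble alone, so no mass is left between consecutive bubbles. For $f(u)=e^{u^p}$, \eqref{eq:sing} reads $u_*(x)\sim(2\ln\frac1{|x-a|})^{1/p}$. Alternative~(A) does occur in annuli, see Remark~\ref{rmk:annulus}. The condition $q>1/2$ is sharp, since for $f(u)=ue^{u^2}$ large solutions in the disc converge weakly to zero \cite{MM}.

\begin{thm}
\label{thm:sing}
Assume \eqref{f1}--\eqref{f2} and let $\Omega$ be simply connected. Then there exist $\la_*>0$, a finite nonempty set $\calS\subset\Omega$ and a positive function $u_*\in H_0^1(\Omega)\cap C^2(\overline\Omega\setminus\calS)$ such that $f(u_*)\in L^1(\Omega)$, $-\Delta u_*=\la_*f(u_*)$ in $\mathcal D'(\Omega)$, and \eqref{eq:sing} holds at every $a\in\calS$.
\end{thm}

The Morse index of a solution is the number of negative Dirichlet eigenvalues of $-\Delta-\la f'(u)$. The solution is degenerate if $0$ is an eigenvalue.

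\begin{thm}
\label{thm:morse}
Assume \eqref{f1}--\eqref{f2} and let $\Omega\subset\rr^2$ be any smooth bounded domain. For every $k\in\mathbb N$, the solutions to \eqref{eq:pb} with Morse index at most $k$ are bounded in $L^\infty(\Omega)$, uniformly in $\la>0$. If $f(0)>0$, the continuum of solutions emanating from $(\la,u)=(0,0)$ contains degenerate solutions of arbitrarily large norm.
\end{thm}

We do not address whether the limit $(\la_*,u_*)$ is unique, or whether \eqref{eq:pb} has infinitely many solutions at $\la=\la_*$.

Our starting point is the mechanism behind the towers which Pistoia and Ricciardi \cite{PR}, following Grossi and Pistoia \cite{GP}, constructed for sinh-Poisson equations. Each bubble sees the faster concentrating ones as a Dirac mass. It therefore solves its own singular Liouville equation \eqref{eq:V}, and the exponents and scales follow from a recursion. In \cite{PR} the inner mass has the opposite sign, so that $\al_j\ge2$, and the domain is taken symmetric in order to remove the kernel which appears when $\al_j/2\in\mathbb N$. In \eqref{eq:pb} the inner mass has the same sign, so that $0<\al_j/2<1$ for $j\ge2$. This suggests that no symmetry should be needed. We prove that the mechanism is in fact rigid: at a point where solutions with bounded mass blow up, the tower is the only possibility.

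The main difficulty is that each peak carries a mass which tends to zero. The theory of \cite{BM} therefore gives no bound on the number of peaks, and a priori they could accumulate along a curve or a Cantor set. The estimates of Sections~\ref{sec:density} and~\ref{sec:profiles} exclude this.

\subsection*{Notation}
We set $F(t)=\int_0^tf$ and $\Omega_d=\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)>d\}$. Solutions to \eqref{eq:pb} are classical. The letters $c,C$ stand for positive constants which may change at each occurrence.

\section{Setting and idea of the proof}
\label{sec:setting}
To a solution $(\la,u)$ we associate the measure $d\mu=\la f(u)\,dx$ on $\Omega$ and the mass $M=\mu(\Omega)$. The following facts are essentially known. They are proved in the Appendix.

\begin{lemma}
\label{lem:global}
There exist $d,C>0$, depending only on $\Omega$ and $f$, such that every solution satisfies
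\[
\la\le C,\qquad M\le C\mu(\Omega_d),\qquad u\le CM\ \mbox{ in }\Omega\setminus\Omega_d.
\]
For every $\la'>0$, $M$ is bounded on the set of solutions with $\la\ge\la'$. If $\Omega$ is simply connected, $M$ is bounded on the set of all solutions.
\end{lemma}

By Green's representation formula,
\begin{equation}
\label{eq:green}
u(y)=\frac1{2\pi}\int\ln\frac1{|y-z|}\,d\mu(z)+h(y),
\end{equation}
where $h$ is harmonic in $\Omega$ and $|\nabla h|\le CM$ in $\Omega_{d/4}$. Fix a center $x\in\Omega_{d/2}$ and take it as the origin. For $0<r\le R:=\min\{1,d/16\}$, let $\ub(r)$ be the mean of $u$ on $\partial B_r$, and set
\[
m(r)=\mu(B_r),\qquad\tau(r)=\int_{|z|\ge r}\frac r{|z|}\,d\mu(z).
\]
Then
\begin{equation}
\label{eq:mtau}
-2\pi r\ub'(r)=m(r),\qquad m+\tau=\int\min\Big\{1,\frac r{|z|}\Big\}d\mu(z),\qquad r(m+\tau)'=\tau.
\end{equation}
Averaging \eqref{eq:green} over $\partial B_r$ we find, for $|y|\le4R$,
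\begin{equation}
\label{eq:osc}
u(y)-\ub(r)=\frac1{2\pi}\int\ln\frac{\max\{r,|z|\}}{|y-z|}\,d\mu(z)+O(M|y|).
\end{equation}
We shall use the estimate of Brezis and Merle \cite{BM} in the following form, which follows at once from Jensen's inequality. If $\omega\ge0$ is a measure with $\omega(B_{4r})\le\bar m$ and $0<\beta<4\pi$, then
\begin{equation}
\label{eq:BM}
\int_{B_{2r}}\exp\Big(\frac\beta{2\pi\bar m}\int_{B_{4r}}\ln\frac{6r}{|y-z|}\,d\omega(z)\Big)dy\le C_\beta r^2.
\end{equation}

At the radius $r=e^{-s}$, the natural height of a solution is $Y(s)$ and the natural unit of mass is $1/\ka(s)$, where
\[
Y(s)=g^{-1}(2s),\qquad\ka(s)=g'(Y(s))=\frac2{Y'(s)}.
\]
The proof of Theorem~\ref{thm:main} has three steps. In Section~\ref{sec:density} we show that $\ka(s)m(r)$ is bounded above at every center, and bounded below at high peaks. In Section~\ref{sec:profiles} we deduce that, at any scale, the rescaled measures converge to at most one Dirac mass, possibly surrounded by one concentric bubble \eqref{def:V}. Hence peaks cannot cluster. In Section~\ref{sec:reflection} we show that around a peak the graph of $s\mapsto\ub(e^{-s})$ is asymptotically reflected by the graph of $Y$, as in the radial picture of \cite{McLeod,Naimen}. Each reflection is a bubble, and the law of reflection is \eqref{def:rec}.

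\section{Properties of the exponents and of the scales}
\label{sec:param}
In this section we study the recursion \eqref{def:rec} and collect the consequences of \eqref{f2} which are used below.

\begin{prop}
\label{prop:rec}
For every $\al\in(0,2]$ there is a unique $\vartheta=\vartheta(\al)\in(0,1)$ with $(2+\al)(1-\vartheta)=2\int_\vartheta^1t^{-q}dt$. The function $\Phi(\al)=2-(2+\al)\vartheta(\al)^q$ is continuous on $(0,2]$ and satisfies $0<\Phi(\al)<\al$. In particular, $\al_j$ decreases strictly to $0$.
\end{prop}

\begin{proof}
Let $I(\vartheta)$ be the mean of $t^{-q}$ over $[\vartheta,1]$. It is continuous and strictly decreasing, with $I(1^-)=1$, and $I(0^+)>2$ because $q>1/2$. Hence $I(\vartheta)=1+\al/2$ has a unique solution, which is continuous in $\al$. Since $I(\vartheta)<\vartheta^{-q}$, we have $\Phi(\al)>0$.

The substitution $v=t^q$ shows that $1/I(\vartheta)$ is the barycenter of $[\vartheta^q,1]$ for the weight $v^{1/q-2}$. This weight is strictly decreasing, so $1/I(\vartheta)<(1+\vartheta^q)/2$. This means $(2+\al)(1+\vartheta^q)>4$, that is, $\Phi(\al)<\al$. A positive limit of $\al_j$ would be a fixed point of $\Phi$, so $\al_j\to0$.
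\end{proof}

We fix $q_0\in(1/2,q)$ and define the strictly concave function
\[
\varphi(t)=2\int_1^t\theta^{-q}\,d\theta,\qquad t>0.
\]

\begin{lemma}
\label{lem:scale}
The following properties hold.
\begin{enumerate}
\item[(i)] There is $s_0\ge1$ such that $q_0\le s\ka'(s)/\ka(s)\le2$ for $s\ge s_0$. Hence
\begin{equation}
\label{eq:kappa}
(s'/s)^{q_0}\le\ka(s')/\ka(s)\le(s'/s)^2\qquad\mbox{for }s_0\le s\le s'.
\end{equation}
\item[(ii)] As $s\to+\infty$, locally uniformly in $t>0$,
\[
\frac{\ka(st)}{\ka(s)}\to t^q,\qquad\frac{\ka(s)}s\big(Y(st)-Y(s)\big)\to\varphi(t).
\]
\item[(iii)] $\ln f\sim g$ and $F\sim f/g'$ at infinity, and $F\le Cf$ on $[0,+\infty)$.
\item[(iv)] For $b=b(s)$ and $s\to+\infty$, the conditions $b=Y(s)+o(s/\ka(s))$ and $\ln f(b)=(2+o(1))s$ are equivalent. They imply that $g'(b)$, $f'(b)/f(b)$ and $f(b)/F(b)$ are all $(1+o(1))\ka(s)$.
\item[(v)] For $s$ large, $0\le(\ln(1+f))'\le18\ka(s)$ on $[0,Y(3s)]$.
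\end{enumerate}
\end{lemma}

\begin{proof}
We have $s\ka'(s)/\ka(s)=(gg''/g'^2)(Y(s))\to q$. This gives (i) and, since $Y'=2/\ka$, also (ii). In particular $g'$ is eventually increasing and tends to $+\infty$. Since $g''/g'^2\to0$, we have $(f/g')'\sim f$. Thus (iii) follows from l'H\^opital's rule and from $F(t)\le tf(t)$. By (ii) and (iii), both conditions in (iv) mean that $b=Y(s+o(s))$, and (iv) follows. Finally, $f'/(1+f)\le2g'$ near infinity and $\ka(3s)\le9\ka(s)$, which gives (v).
\end{proof}

\section{The density estimates}
\label{sec:density}
We fix $M_0>0$. From now on, constants may depend on $\Omega$, $f$ and $M_0$, but not on the solution or on the center. This section is devoted to the following result.

\begin{prop}
\label{prop:density}
There exist $\la_0,r_0,c_0,C>0$ with the following properties. The solutions with $M\le M_0$ and $\la<\la_0$ satisfy $u\le C$ in $\Omega$. The solutions in the class
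\[
\calK=\{(\la,u):\ M\le M_0,\ \la\ge\la_0\}
\]
satisfy, for every center $x\in\Omega_{d/2}$ and every $r=e^{-s}\le r_0$:
\begin{enumerate}
\item[(i)] $m(r)+\tau(r)\le C/\ka(s)$;
\item[(ii)] $\ub(r)\le Y(s)+o(s/\ka(s))$, uniformly as $s\to+\infty$;
\item[(iii)] if $u(x)>Y(2s)$, then $m(r)\ge c_0/\ka(s)$.
\end{enumerate}
\end{prop}

We need three lemmas. For a smooth vector field $X$ with compact support, set
\[
K_X(y,z)=\frac{(X(y)-X(z))\cdot(y-z)}{|y-z|^2},\qquad K_X(y,y)=0.
\]
If $X$ is supported in $\Omega$, then $\la\int F(u)\dv X=-\int X\cdot\nabla u\,d\mu$. We insert \eqref{eq:green} and symmetrize the double integral, a device used for instance in \cite{SS}. This gives
\begin{equation}
\label{eq:stat}
\la\int_\Omega F(u)\dv X=\frac1{4\pi}\iint K_X\,d\mu\,d\mu-\int X\cdot\nabla h\,d\mu.
\end{equation}

\begin{lemma}
\label{lem:poho}
There is $C$, depending only on $\Omega$, such that for every solution, every center $x\in\Omega_{d/2}$ and every $r\le R$,
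\[
m(r)^2\le8\pi\la\int_{B_{2r}}F(u)+C\big(m(r)+\tau(r)\big)\big(\tau(r)+Mr\big).
\]
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,+\infty)$. We take $X(y)=\chi(|y|/r)y$ in \eqref{eq:stat}. Then $\dv X\le2$, and $K_X=1$ off the diagonal of $B_r\times B_r$. Moreover $K_X=0$ if both points lie outside $B_{2r}$, and $|K_X(y,z)|\le Cr/|z|$ if $|y|<2r$ and $|z|\ge r$. Hence
\[
\Big|\iint K_X\,d\mu\,d\mu-m(r)^2\Big|\le Cm(2r)\tau(r).
\]
The last term in \eqref{eq:stat} is $O(Mr\,m(2r))$, and $m(2r)\le m(r)+2\tau(r)$.
\end{proof}

In the rest of this section $M\le M_0$. We set
\[
E(r)=m(r)+\tau(r)+2\sqrt r,\qquad L(r)=\ln\frac1{\la r^2}.
\]
By \eqref{eq:mtau}, $rE'(r)=\tau(r)+\sqrt r$. Given $\eps\in(0,1/2)$, we say that a radius $r\le R$ is \emph{flat} if
\[
rE'(r)\le\eps m(r).
\]

\begin{lemma}
\label{lem:flat}
There exist $\eps\in(0,1/2)$, $K>4$ and $L_0\ge8s_0$ such that, if $r$ is flat and $L=L(r)\ge L_0$, then:
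\begin{enumerate}
\item[(i)] $m(r)\le9\pi/\ka(L/8)$;
\item[(ii)] $\ub(r)+m(r)>b$ for every $b\ge Y(s_0)$ with $Kg(b)\le L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q_0>1/2$, we can fix $K>4$ such that
\[
p_0:=\int_{4/K}^1t^{-q_0}\,dt>2.
\]
We then fix $A$ and $\beta$ with $8\pi<A<9\pi$ and $A/p_0<\beta<4\pi$. In this proof $m=m(r)$, and $o(1)$ denotes quantities which tend to zero as $\eps\to0$ and $L_0\to+\infty$.

By flatness and the bound on $\la$, we have $m(4r)=(1+o(1))m$ and $m^2\ge r\ge ce^{-L/2}$. Lemma~\ref{lem:poho} gives
\[
m^2\le(8\pi+o(1))\la\int_{B_{2r}}F(u).
\]
We split $B_{2r}$ into
\[
D_1=\{u\le Y(L/8)\},\qquad D_2=\{u>Y(L/8),\ mg'(u)\ge A\},
\]
and the remaining set $D_3$. By Lemma~\ref{lem:scale}(iii), $F(u)\le e^{L/3}$ in $D_1$ and $F(u)\le(1+o(1))mf(u)/A$ in $D_2$. Therefore
\[
\la\int_{D_1}F(u)\le4\pi e^{-2L/3}=o(1)m^2,\qquad\la\int_{D_2}F(u)\le\frac{1+o(1)}Am^2.
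\]
Since $A>8\pi$, we conclude that
\begin{equation}
\label{eq:D3}
\la\int_{D_3}F(u)\ge\Big(\frac1{8\pi}-\frac1A+o(1)\Big)m^2>0.
\end{equation}
Thus $D_3\ne\emptyset$. In $D_3$ we have $m\ka(L/8)\le mg'(u)<A$, which proves (i).

Suppose that (ii) fails for some $b$. In \eqref{eq:osc} with $y\in B_{2r}$, the points $|z|\ge4r$ and the remainder contribute at most $C(\tau(r)+r)\le m$. Hence
\[
u(y)-b\le N(y):=\frac1{2\pi}\int_{B_{4r}}\ln\frac{6r}{|y-z|}\,d\mu(z)\qquad\mbox{in }B_{2r}.
\]
At a point of $D_3$ write $u=Y(T)$. Then $T>L/8$, so that $s_0\le g(b)/2\le4T/K$. By \eqref{eq:kappa},
\[
u-b\ge\int_{4T/K}^T\frac{2\,ds}{\ka(s)}\ge p_0\frac{2T}{\ka(T)}=p_0\frac{g(u)}{g'(u)}\ge\frac{p_0m}Ag(u).
\]
Consequently $F(u)\le e^{(1+o(1))g(u)}\le\exp(\beta N/m(4r))$ in $D_3$. Now \eqref{eq:BM} yields
\[
\la\int_{D_3}F(u)\le C\la r^2=Ce^{-L}=o(1)m^2,
\]
which contradicts \eqref{eq:D3}.
\end{proof}

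We fix $\eps,K,L_0$ as above and set $C_1=2+1/\eps$.

\begin{lemma}
\label{lem:reg}
Let $\rho\le R$ and $b\ge Y(s_0)$ satisfy
\[
L(\rho)\ge\max\{L_0,Kg(b)\},\qquad\ub(\rho)+C_1E(\rho)\le b.
\]
Then $u(x)\le b$.
\end{lemma}

\begin{proof}
If no radius in $(r,\rho]$ is flat, then $-\ub'\le E'/\eps$ there by \eqref{eq:mtau}. Therefore
\[
\ub(r)+m(r)\le\ub(\rho)+E(\rho)/\eps+E(\rho)\le b.
\]
If $(0,\rho]$ contained a flat radius, the largest one would thus contradict Lemma~\ref{lem:flat}(ii). Hence the inequality holds for all $r\le\rho$, and we let $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
There is a constant $b\ge Y(s_0)$ such that $\ub(R)+C_1E(R)\le b$ at all centers. If $\la$ is smaller than some $\la_0>0$, Lemma~\ref{lem:reg} applies with $\rho=R$ and gives $u\le b$ in $\Omega_{d/2}$. Together with Lemma~\ref{lem:global}, this proves the first assertion. From now on $(\la,u)\in\calK$, so that $L(e^{-s})=2s+O(1)$.

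Proof of (i). Let $\psi(r)=E(r)\ka(\ln\frac1r)$ for $r\le r_1$, where $r_1$ is small and fixed. At a flat radius $E\le2m$, so $\psi\le C$ by Lemma~\ref{lem:flat}(i) and \eqref{eq:kappa}. At any other radius $E\le C_1rE'$, so that $r\psi'/\psi\ge1/C_1-2/s>0$. Increasing $r$ until we reach a flat radius or $r_1$, we find $\psi(r)\le\max\{C,\psi(r_1)\}$. Thus
\begin{equation}
\label{eq:E}
E(r)\le C/\ka(s).
\end{equation}

Proof of (ii). The mean over $y\in B_r$ of the modulus of the kernel in \eqref{eq:osc} is at most $C\min\{1,r/|z|\}$. Hence the mean of $|u-\ub(r)|$ over $B_r$ is at most $CE(r)$, and $u\ge\ub(r)-C/\ka(s)$ on half of $B_r$. It follows that
\[
\la_0\frac{\pi r^2}2f\big((\ub(r)-C/\ka(s))^+\big)\le M_0.
\]
We conclude by Lemma~\ref{lem:scale}(iv).

Proof of (iii). Let $c_0=1/(8K)$ and suppose that $m(r)<c_0/\ka(s)$. We take $\rho=r^{3K}$ and $b=Y(2s)$. For $s$ large, $L(\rho)=6Ks+O(1)\ge\max\{L_0,Kg(b)\}$. By \eqref{eq:mtau}, $\ub(\rho)\le\ub(r)+Ks\,m(r)$. Using (ii) and \eqref{eq:E}, we obtain for $s$ large
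\[
\ub(\rho)+C_1E(\rho)\le Y(3s/2)+\frac{s/8+C}{\ka(s)}\le Y(3s/2)+\frac s{\ka(2s)}\le Y(2s).
\]
Lemma~\ref{lem:reg} gives $u(x)\le Y(2s)$.
\end{proof}

\section{The limit profiles}
\label{sec:profiles}
Let $(\la_n,u_n)\in\calK$, $x_n\in\Omega_d$ and $r_n=e^{-s_n}\to0$ be arbitrary. With $\ka_n=\ka(s_n)$, and with means taken around $x_n$, we define
\begin{align*}
w_n(y)&=\ka_n\big(u_n(x_n+r_ny)-\ub_n(r_n)\big),\\
V_n(y)&=\ka_n\la_nr_n^2f(u_n(x_n+r_ny)),\\
\Pi_n(y)&=\ka_n^2\la_nr_n^2F(u_n(x_n+r_ny)).
\end{align*}
Thus $-\Delta w_n=V_n$ in the rescaled domain, outside of which we set $V_n=0$. By Proposition~\ref{prop:density}(i),
\begin{equation}
\label{eq:tail}
\limsup_{n\to\infty}\int\min\{1,\varrho/|z|\}V_n(z)\,dz\le C\qquad\mbox{for every }\varrho>0,
\end{equation}
with $C$ independent of $\varrho$. Up to a subsequence, $V_n\,dy$ converges vaguely to a finite measure $\nu$, which we call a \emph{profile} at the radii $r_n$. Since $\ka_nr_n\to0$, \eqref{eq:osc} and \eqref{eq:tail} give
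\begin{equation}
\label{eq:w}
w_n\to w\ \mbox{ in }L^1_{\rm loc}(\rr^2),\qquad w(y)=\frac1{2\pi}\int\ln\frac{\max\{1,|z|\}}{|y-z|}\,d\nu(z).
\end{equation}
We denote by $Z$ the set of atoms of $\nu$. In this section we classify the profiles.

\begin{prop}
\label{prop:profile}
There exist $\xi\in\rr^2$ and $\beta\ge0$ such that $\nu=\beta\Dirac_\xi+V\,dy$, where either $V\equiv0$, or
\[
V=V_\de^\al(\cdot-\xi),\qquad\beta=2\pi(2-\al),\qquad\mbox{for some }\al\in(0,2],\ \de>0.
\]
Up to a subsequence, $w_n\to w$, $V_n\to V$ and $\Pi_n\to V$ locally uniformly in $\rr^2\setminus Z$. If $V\not\equiv0$, then also $\la_nr_n^2f'(u_n(x_n+r_n\cdot))\to V$ in the same sense.
\end{prop}

Before the proof, we note that this separates the peaks.

\begin{cor}
\label{cor:twopoint}
There is $\rho_0>0$ such that, for all $(\la,u)\in\calK$ and all $x,x'\in\Omega$ with $0<|x-x'|\le\rho_0$,
\[
\min\{u(x),u(x')\}\le Y\Big(3\ln\frac1{|x-x'|}\Big).
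\]
\end{cor}

\begin{proof}
Otherwise there are solutions in $\calK$ and points with $r_n=|x_n-x_n'|\to0$ and $u_n(x_n),u_n(x_n')>Y(3s_n)$. By Lemma~\ref{lem:global}, these points lie in $\Omega_d$ for $n$ large. For every fixed $\varrho>0$, Proposition~\ref{prop:density}(iii) applies at both points with the radius $\varrho r_n$. Hence a profile at the radii $r_n$ has an atom at $0$ and another on the unit circle, against Proposition~\ref{prop:profile}.
\end{proof}

The proof of Proposition~\ref{prop:profile} requires three lemmas.

\begin{lemma}
\label{lem:structure}
The set $Z$ is finite, and $\nu=\sum_{\xi\in Z}\beta_\xi\Dirac_\xi+V\,dy$, where $V$ is a nonnegative constant multiple of $e^w$. The convergence statements of Proposition~\ref{prop:profile} hold. If $X\in C_c^\infty(\rr^2;\rr^2)$ is constant near each point of $Z$, then
\begin{equation}
\label{eq:statlim}
4\pi\int V\dv X=\iint K_X\,d\nu\,d\nu.
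\end{equation}
\end{lemma}

\begin{proof}
Let $c_1=\min\{c_0/2,1/3\}$ and suppose that $\nu(\{y_0\})<c_1$. Choose $\varrho>0$ with $\nu(\overline{B_{4\varrho}(y_0)})<c_1$, and let $B=B_{2\varrho}(y_0)$. We apply Proposition~\ref{prop:density}(iii) with the radius $\varrho r_n$ at the centers $x_n+r_ny$, $y\in B$. For $n$ large it gives $u_n(x_n+r_ny)\le Y(3s_n)$ in $B$. Set $\widetilde V_n=V_n+\ka_n\la_nr_n^2=V_n+o(1)$. By Lemma~\ref{lem:scale}(v),
\begin{equation}
\label{eq:lip}
|\ln\widetilde V_n(y)-\ln\widetilde V_n(y')|\le18|w_n(y)-w_n(y')|
\end{equation}
whenever $u_n\le Y(3s_n)$ at both of the corresponding points. Since $\widetilde V_n$ and $w_n$ are bounded in $L^1(B)$, there are $y_n'\in B$ with $\widetilde V_n(y_n')+|w_n(y_n')|\le C$. Hence $V_n\le Ce^{18|w_n|}$ in $B$. On the other hand, by \eqref{eq:osc} and \eqref{eq:tail},
\[
|w_n(y)|\le C+\frac1{2\pi}\int_{B_{4\varrho}(y_0)}\ln\frac{6\varrho}{|y-z|}V_n(z)\,dz\qquad\mbox{in }B.
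\]
As $36c_1<4\pi$, \eqref{eq:BM} shows that $V_n$ is bounded in $L^2(B)$. By elliptic estimates, $w_n\to w$ uniformly in $B_\varrho(y_0)$, and $V_n$ is bounded there. In particular $y_0\notin Z$. Thus every atom has mass at least $c_1$, and $Z$ is finite.

Fix $y_*\notin Z$ and pass to a subsequence along which $V_n(y_*)$ converges. Suppose first that the limit is positive. By \eqref{eq:lip}, on each compact subset of $\rr^2\setminus Z$ the functions $V_n$ lie between two positive constants, so that $\ln f(u_n)=(2+o(1))s_n$. Lemma~\ref{lem:scale}(iv) then gives
\[
\ln V_n(y)-\ln V_n(y_*)=(1+o(1))\big(w_n(y)-w_n(y_*)\big).
\]
It also shows that $\Pi_n$ and $\la_nr_n^2f'(u_n)$ are both $(1+o(1))V_n$. The assertions on $V$ and on convergence follow.

If the limit is zero, then $V_n\to0$ locally uniformly in $\rr^2\setminus Z$ by \eqref{eq:lip}. The same holds for $\Pi_n$. Indeed, $\Pi_n\le CV_n$ where $u_n\ge Y(s_n/2)$, and $\Pi_n\le\ka_n^2e^{-s_n/2}$ elsewhere.

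Finally, \eqref{eq:stat} rescales to
\[
4\pi\int\Pi_n\dv X=\iint K_X(y,z)V_n(y)V_n(z)\,dy\,dz+O(\ka_nr_n).
\]
The support of $\dv X$ is a compact subset of $\rr^2\setminus Z$. The kernel $K_X$ is bounded, continuous off the diagonal, and zero near each $(\xi,\xi)$ with $\xi\in Z$. The rest of the diagonal is $\nu\otimes\nu$-negligible. By \eqref{eq:tail}, the region where $|y|>\varrho$ or $|z|>\varrho$ contributes $O(1/\varrho)$ for $\varrho$ large. We can therefore pass to the limit, and we obtain \eqref{eq:statlim}.
\end{proof}

\begin{lemma}
\label{lem:local}
Suppose that $V\not\equiv0$. Then $V(y)=(c+o(1))|y|^{-\Lambda}$ as $|y|\to\infty$, with $c>0$ and $\Lambda>2$. For every $\xi\in Z$, the function $|V(\xi+z)-V(\xi-z)|/|z|$ is integrable near $z=0$.
\end{lemma}

\begin{proof}
Take $\xi$ as the origin. Near $0$ we have $V=|z|^{-\theta}e^v$, where $\theta=\beta_\xi/2\pi$ and $-\Delta v=V\in L^1$. The superharmonic function $v$ is locally bounded below, so $\theta<2$. By \eqref{eq:BM} on small discs, every power of $e^v$ is integrable near $0$. Hence $V\in L^k$ near $0$ for some $k>1$, and $v$ is continuous.

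Let $v_o,V_o$ be the odd parts of $v,V$. Then $-\Delta v_o=V_o$ and $|V_o|\le C|z|^{-\theta}|v_o|$. Suppose that $|v_o|\le C|z|^\eta$, which is true for $\eta=0$. If $\theta-\eta<1$, then $|V_o|/|z|$ is integrable near $0$, as required. Otherwise $V_o\in L^k$ for $1<k<2/(\theta-\eta)$, so that $v_o\in W^{2,k}\subset C^{0,2-2/k}$ near $0$. Since $v_o(0)=0$, we can then replace $\eta$ by $\eta+(2-\theta)/2$. After finitely many steps $\theta-\eta<1$.

Let $\Lambda=\nu(\rr^2)/2\pi$ and $\widehat V(z)=|z|^{-4}V(z/|z|^2)$. Performing the inversion in \eqref{eq:w}, we find $\widehat V=|z|^{\Lambda-4}e^{\hat v}$, with $-\Delta\hat v=\widehat V\in L^1$ near $0$. As above, $4-\Lambda<2$ and $\hat v$ is continuous.
\end{proof}

\begin{lemma}
\label{lem:balance}
For every $\xi\in Z$,
\begin{equation}
\label{eq:balance}
\lim_{\varrho\to0}\int_{|z-\xi|>\varrho}\frac{z-\xi}{|z-\xi|^2}\,d\nu(z)=0.
\end{equation}
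\end{lemma}

\begin{proof}
Take $\xi$ as the origin, and let $\nu_e,\nu_o$ be the even and odd parts of $\nu$. We have $\int|z|^{-1}d|\nu_o|<\infty$. This is clear if $V\equiv0$, and it follows from Lemma~\ref{lem:local} otherwise.

We use \eqref{eq:statlim} with $X(y)=\chi(|y|/\varrho)\mathbf e$, where $|\mathbf e|=1$, $\varrho$ is small and $\chi$ is the cut-off function from the proof of Lemma~\ref{lem:poho}. Since $\dv X$ is odd, the left hand side is $O(\varrho^{-1}|\nu_o|(B_{2\varrho}))$, which tends to $0$ with $\varrho$. Since $K_X(-y,-z)=-K_X(y,z)$, the right hand side equals
\[
2\iint K_X(y,z)\,d\nu_e(y)\,d\nu_o(z).
\]
We have $|K_X(y,z)|\le C/|z|$, with $C$ independent of $\varrho$. For $z\ne0$ and $\varrho\to0$, $K_X(y,z)$ tends to $-\mathbf e\cdot z/|z|^2$ if $y=0$, and to $0$ otherwise. By dominated convergence, $\beta_\xi\int z|z|^{-2}d\nu_o(z)=0$. This is \eqref{eq:balance}.
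\end{proof}

We conclude by the method of moving planes, in an integral form similar to \cite{CLO}. The use of moving planes to exclude clusters of bubbles goes back to \cite{Li}.

\begin{proof}[Proof of Proposition~\ref{prop:profile}]
If $V\equiv0$, then \eqref{eq:balance} at an extreme point of the convex hull of $Z$ shows that $Z$ has at most one point. If $V\not\equiv0$ and $Z=\emptyset$, then $-\Delta\ln V=V$ in $\rr^2$ with $V\in L^1(\rr^2)$. By the classification of Chen and Li \cite{CL}, $V=V_\de^2(\cdot-\xi)$.

It remains to consider the case $V\not\equiv0$, $Z\ne\emptyset$. Choose any direction as the $y_1$-axis, and translate so that $\max_{\xi\in Z}\xi_1=0$. For $t>0$ let $H_t=\{y_1>t\}$, let $y^t$ be the reflection of $y$ across $\partial H_t$, and set $W_t(y)=\ln V(y^t)-\ln V(y)$ in $H_t$. By \eqref{eq:w},
\begin{equation}
\label{eq:Wt}
W_t(y)=\int_{H_t}G_t(y,z)\big(V(z^t)-V(z)\big)dz+\sum_{\xi\in Z}\beta_\xi G_t(y,\xi^t),
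\end{equation}
where, for $y,z\in H_t$,
\[
0<2\pi G_t(y,z)=\ln\frac{|y-z^t|}{|y-z|}\le\ln(1+2|z|)+\ln^+\frac1{|y-z|}.
\]
By Lemma~\ref{lem:local}, the negative part $W_t^-$ is bounded. Moreover $V(z)-V(z^t)\le V(z)W_t^-(z)$. Setting $N_t=\{y\in H_t:W_t(y)<0\}$, we deduce from \eqref{eq:Wt} that
\[
\|W_t^-\|_\infty\le\omega(t)\|W_t^-\|_\infty,\qquad
\omega(t):=C\Big(\int_{N_t}V\ln(2+|z|)\,dz+\|V\|_{L^2(N_t)}\Big).
\]
Thus $W_t\ge0$ whenever $\omega(t)<1$. By Lemma~\ref{lem:local}, this is the case for $t$ large.

The set of $t>0$ such that $W_t\ge0$ is closed in $(0,+\infty)$. It is also open. Indeed, if $W_{\bar t}\ge0$, then $W_{\bar t}>0$ by \eqref{eq:Wt}, because $Z\ne\emptyset$. Hence the characteristic function of $N_t$ tends to $0$ almost everywhere as $t\to\bar t$, and $\omega(t)\to0$ by dominated convergence. Therefore $W_t\ge0$ for all $t>0$, and in the limit $V(z^0)\ge V(z)$ in $H_0$.

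Take $\xi\in Z$ with $\xi_1=0$. The first component of \eqref{eq:balance} reads
\[
\int_{H_0}\frac{z_1}{|z-\xi|^2}\big(V(z)-V(z^0)\big)dz+\sum_{\xi'\in Z\setminus\{\xi\}}\beta_{\xi'}\frac{\xi_1'}{|\xi'-\xi|^2}=0.
\]
All terms are nonpositive. Hence $Z\subset\partial H_0$, and $V$ is symmetric with respect to $\partial H_0$. Since the direction was arbitrary, $Z=\{\xi\}$ and $V$ is radial about $\xi$.

As a function of $\ln|y-\xi|$, $v=\ln(|y-\xi|^2V)$ solves $v''=-e^v$. Integrating, we find $V=V_\de^\al(\cdot-\xi)$ for some $\al,\de>0$. Comparison with \eqref{eq:V} gives $\beta_\xi=2\pi(2-\al)$, so $\al<2$.
\end{proof}

\section{The reflection law}
\label{sec:reflection}
Throughout this section $(\la_n,u_n)\in\calK$, and $x_n\in\Omega_d$ is a maximum point of $u_n$ in $B_\rho(x_n)$ for a fixed $\rho>0$, with $\ga_n=u_n(x_n)\to+\infty$. All means and profiles are centered at $x_n$. We define
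\[
\de_{1,n}=\Big(\frac8{\la_nf'(\ga_n)}\Big)^{1/2},\qquad\ell_n=\ln\frac1{\de_{1,n}},\qquad U_n(s)=\ub_n(e^{-s}).
\]
By \eqref{eq:kappa}, $1\le g'\le Cg^2$ near infinity, so $\ln f'\sim\ln f$. Hence, by Lemma~\ref{lem:scale},
\begin{equation}
\label{eq:gamma}
g(\ga_n)\sim2\ell_n,\qquad g'(\ga_n)\sim\ka(\ell_n),\qquad\ga_n=Y(\ell_n)+o(\ell_n/\ka(\ell_n)).
\end{equation}

Given any sequence $s_n\to+\infty$, we set $\ka_n=\ka(s_n)$ and
\[
\zeta_n(t)=\frac{\ka_n}{s_n}\big(U_n(s_nt)-Y(s_n)\big),\qquad\mbox{so that}\qquad\zeta_n'(t)=\frac{\ka_n}{2\pi}m_n(e^{-s_nt}).
\]
The functions $\zeta_n'$ are positive and decreasing. By Proposition~\ref{prop:density}(i), they are locally uniformly bounded in $(0,+\infty)$. Up to a subsequence, $\zeta_n'$ converges pointwise to a nonincreasing function $\sigma\ge0$, and $\zeta_n\to\zeta$ locally uniformly. Here either $\zeta\equiv-\infty$, or $\zeta$ is concave with one-sided derivatives $\sigma(t^\pm)$. By Proposition~\ref{prop:density}(ii) and Lemma~\ref{lem:scale}(ii), $\zeta\le\varphi$.

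\begin{prop}
\label{prop:reflection}
The function $\sigma$ is constant on each component of $\{\zeta<\varphi\}$. Let $t\in(0,+\infty)$ be an endpoint of such a component. Then:
\begin{enumerate}
\item[(i)] $t$ is an isolated point of $\{\zeta=\varphi\}$, and there is $\al\in(0,2]$, which we call the exponent at $t$, such that
\[
t^q\sigma(t^+)=2-\al,\qquad t^q\sigma(t^-)=2+\al;
\]
\item[(ii)] there are $\theta_n\to t$ such that every profile at the radii $e^{-s_n\theta_n}$ has density $V_1^\al$;
\item[(iii)] the component to the left of $t$ is $(\vartheta(\al)t,t)$, and the exponent at $\vartheta(\al)t$ is $\Phi(\al)$.
\end{enumerate}
\end{prop}

We first show that all bubbles are concentric.

\begin{lemma}
\label{lem:center}
The profile at the radii $\de_{1,n}$ is $V_1^2\,dy$. Along any subsequence and at any radii $r_n\to0$, every profile is radial about $0$. Consequently
\begin{equation}
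\label{eq:circle}
\ka(s)\max_{|x-x_n|=e^{-s}}|u_n(x)-U_n(s)|\to0\qquad\mbox{as }\min\{n,s\}\to+\infty.
\end{equation}
\end{lemma}

\begin{proof}
Let $r_n=e^{-s_n}\to0$. On compact sets we have
\[
V_n\le V_n(0)=(8+o(1))\frac{r_n^2}{\de_{1,n}^2}\,\frac{\ka(s_n)}{\ka(\ell_n)}.
\]
If $r_n/\de_{1,n}$ is bounded, so is $V_n(0)$, by \eqref{eq:kappa}. The profile then has no atoms, and $V$ attains its maximum at $0$. By Proposition~\ref{prop:profile}, $V\equiv0$ or $V=V_\de^2$. If $r_n=\de_{1,n}$, then $V(0)=8$, so that $V=V_1^2$.

Suppose now that $r_n/\de_{1,n}\to+\infty$, and fix $\varrho>0$. If $\ga_n>Y(3s_n)$, Proposition~\ref{prop:density}(iii) gives $m_n(\varrho r_n)\ge c/\ka(s_n)$ for $n$ large. Otherwise $\ell_n\le4s_n$ by \eqref{eq:gamma}, and
\[
m_n(\varrho r_n)\ge m_n(\de_{1,n})=\frac{4\pi+o(1)}{\ka(\ell_n)}\ge\frac c{\ka(s_n)}.
\]
In both cases $c$ is independent of $\varrho$. Thus the profile has an atom at $0$, and it is radial about $0$ by Proposition~\ref{prop:profile}.

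In all cases $w$ is radial, $w_n\to w$ uniformly on the unit circle, and $w_n$ has zero mean there. This proves \eqref{eq:circle}.
\end{proof}

Next, we set $P_n(s)=\la_ne^{-2s}F(U_n(s))$ and $Q_n(t)=\ka_n^2P_n(s_nt)$.

\begin{lemma}
\label{lem:energy}
Locally uniformly in $t>0$,
\begin{equation}
\label{eq:energy}
\Big(\frac12\zeta_n'^2+Q_n\Big)'=(\varphi'+o(1))\zeta_n''+o(1).
\end{equation}
Moreover, $Q_n\to0$ in $L^1_{\rm loc}(0,+\infty)$, and $\zeta_n''\to0$ locally uniformly in $\{\zeta<\varphi\}$.
\end{lemma}

\begin{proof}
Let $J_n(s)=\la_ne^{-2s}f(U_n(s))$. The quantity $-U_n''(s)$ is the mean of $\la_ne^{-2s}f(u_n)$ over the circle $|x-x_n|=e^{-s}$, and
\[
\Big(\frac12U_n'^2+P_n\Big)'=U_n'(U_n''+J_n)-2P_n.
\]
We let $\min\{n,s\}\to+\infty$ and distinguish two cases.

If $J_n(s)\ge s^{-10}$, then $\ln f(U_n(s))=(2+o(1))s$, in view of Proposition~\ref{prop:density}(ii). By \eqref{eq:circle} and Lemma~\ref{lem:scale}(iv),
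\[
-U_n''=(1+o(1))J_n,\qquad P_n=(1+o(1))J_n/\ka(s).
\]
If $J_n(s)<s^{-10}$, then \eqref{eq:circle} and Lemma~\ref{lem:scale}(v) give $1+f(u_n)\le2(1+f(U_n))$ on the circle. Since $F\le Cf$, both $U_n''$ and $P_n$ are then $O(s^{-10})$.

As $0\le U_n'\le C/\ka(s)$, in both cases we obtain
\[
\Big(\frac12U_n'^2+P_n\Big)'=\frac{2+o(1)}{\ka(s)}U_n''+O(s^{-10}),\qquad P_n\le\frac{2|U_n''|}{\ka(s)}+O(s^{-10}).
\]
Since $\ka_n\le Cs_n^2$, the first relation rescales to \eqref{eq:energy}. The second gives $Q_n\le C|\zeta_n''|/s_n+o(1)$, and $\zeta_n''$ is bounded in $L^1_{\rm loc}$. Hence $Q_n\to0$ in $L^1_{\rm loc}$.

On a compact subset of $\{\zeta<\varphi\}$ we have $U_n(s_nt)\le Y((1-\eta)s_nt)$ for some $\eta>0$ and $n$ large. We are then in the second case, and $|\zeta_n''|\le C\ka_ns_n^{-9}\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reflection}]
The first assertion follows from Lemma~\ref{lem:energy}. Up to a subsequence, $Q_n\to0$ almost everywhere. Write $\sigma_\pm=\sigma(t^\pm)$.

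Proof of (i). Since $\zeta\le\varphi$ with equality at $t$, we have $\sigma_+\le\varphi'(t)\le\sigma_-$. On one side of $t$ the function $\zeta$ is affine, while $\varphi$ is strictly concave. The corresponding inequality is therefore strict, and $\sigma_+<\sigma_-$. We integrate \eqref{eq:energy} between points $t'<t<t''$ at which $Q_n\to0$. Letting $n\to\infty$ and then $t',t''\to t$, we find
\[
\frac12(\sigma_-^2-\sigma_+^2)=\varphi'(t)(\sigma_--\sigma_+).
\]
Hence $\sigma_-+\sigma_+=2\varphi'(t)=4t^{-q}$. This gives the two formulae with $\al>0$, and $\al\le2$ because $\sigma_+\ge0$. Since $\sigma_+<\varphi'(t)<\sigma_-$, the point $t$ is isolated in $\{\zeta=\varphi\}$.

Proof of (ii). By the last inequalities, there are $\theta_n\to t$ with $\zeta_n'(\theta_n)=\varphi'(t)$. Integrating \eqref{eq:energy} from $\theta_n$ to $t''$ in the same way, we obtain
\[
Q_n(\theta_n)\to\frac12\sigma_+^2-\frac12\varphi'(t)^2+\varphi'(t)(\varphi'(t)-\sigma_+)=\frac{\al^2}{2t^{2q}}.
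\]
Consider a profile at the radii $e^{-s_n\theta_n}$. It is radial by Lemma~\ref{lem:center}, and $\ka(s_n\theta_n)/\ka_n\to t^q$. Since $\Pi_n\to V$ uniformly on the unit circle and $F$ is increasing, it follows that
\[
V=\frac{\al^2}2\ \mbox{ on }\partial B_1,\qquad\nu(B_1)=2\pi t^q\varphi'(t)=4\pi.
\]
Thus $V=V_\de^{\al'}$ for some $\al',\de>0$, and $\nu(B_1)=2\pi(2-\al')+4\pi\al'/(1+\de^{\al'})$. The second condition gives $\de=1$, and then the first gives $\al'=\al$.

Proof of (iii). In the component to the left of $t$, the graph of $\zeta$ lies on the line through $(t,\varphi(t))$ with slope $(2+\al)t^{-q}$. By the definition of $\vartheta(\al)$, this line meets the graph of $\varphi$ again exactly at $\vartheta(\al)t$. The exponent there is $2-(\vartheta(\al)t)^q(2+\al)t^{-q}=\Phi(\al)$.
\end{proof}

\section{The tower and the proof of Theorem~\ref{thm:main}}
\label{sec:main}
We can now combine the previous results.

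\begin{proof}[Proof of Theorem~\ref{thm:main}]
Up to a subsequence, the masses $M_n$ either tend to $+\infty$ or are bounded. In the first case, Lemma~\ref{lem:global} shows that $\Omega$ is not simply connected, that $\la_n\to0$ and that $\mu_n(\Omega_d)\to+\infty$. The Green's function of $\Omega$ is bounded below by a positive constant on compact subsets of $\Omega\times\Omega$, so (A) holds.

Suppose that $M_n\le M_0$. By Proposition~\ref{prop:density}, $(\la_n,u_n)\in\calK$ for $n$ large, and we may assume that $\la_n\to\la_*\in(0,+\infty)$.

\smallskip
\textit{Claim~1. Up to a subsequence, blow-up occurs at finitely many points.}

Call $a$ a blow-up point if $u_n(x_n)\to+\infty$ for some $x_n\to a$. Blow-up points lie in $\overline{\Omega_d}$ by Lemma~\ref{lem:global}. By Corollary~\ref{cor:twopoint}, any two of them are at distance at least $\rho_0$. As long as $u_n$ is not locally bounded away from the blow-up points already found, we can extract a subsequence with one more blow-up point. This process must stop. We obtain a finite nonempty set $\calS$ such that $u_n$ is locally bounded in $\overline\Omega\setminus\calS$. By elliptic estimates, we may assume that $u_n\to u_*$ in $C^2_{\rm loc}(\overline\Omega\setminus\calS)$.

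For $a\in\calS$ and $\rho>0$ small, let $x_n$ be a maximum point of $u_n$ in $\overline{B_{2\rho}(a)}$. Then $x_n\to a$, and we are in the situation of Section~\ref{sec:reflection}.

\smallskip
\textit{Claim~2. $f(u_n)\to f(u_*)$ in $L^1(\Omega)$ and $u_n\to u_*$ in $H_0^1(\Omega)$.}

The first statement follows from Claim~1 and Proposition~\ref{prop:density}(i). By Corollary~\ref{cor:twopoint}, $u_n(x)\le Y(3\ln\frac1{|x-x_n|})$ in a fixed neighborhood of $a$. By \eqref{eq:kappa}, $\ka(s)\ge cs^{q_0}$ and $Y(s)\le Cs^{1-q_0}$. For $r=e^{-s}$ small, Fubini's theorem and Proposition~\ref{prop:density}(i) give
\[
\int_{B_r(x_n)}u_n\,d\mu_n\le Y(3s)m_n(r)+3\int_s^{+\infty}Y'(3s')m_n(e^{-s'})\,ds'\le Cs^{1-2q_0}.
\]
The right hand side tends to $0$ with $r$, because $q_0>1/2$. Now
\[
\int_\Omega|\nabla(u_n-u_k)|^2=\int_\Omega(u_n-u_k)\big(\la_nf(u_n)-\la_kf(u_k)\big).
\]
The last integrand is at most $\la_nu_nf(u_n)+\la_ku_kf(u_k)$, and it tends to $0$ uniformly away from $\calS$. Hence $u_n$ is a Cauchy sequence in $H_0^1(\Omega)$.

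\smallskip
\textit{Claim~3. Property {\rm(ii)} holds.}

We apply Proposition~\ref{prop:reflection} with $s_n=\ell_n$. By Lemma~\ref{lem:center},
\[
\ga_n-C/\ka(\ell_n)\le U_n(s)\le\ga_n\qquad\mbox{for }s\ge\ell_n.
\]
In view of \eqref{eq:gamma}, $\zeta=0$ on $[1,+\infty)$. Thus $(1,+\infty)$ is a component of $\{\zeta<\varphi\}$, and the exponent at $t_1=1$ is $\al_1=2$. By induction, Proposition~\ref{prop:reflection}(iii) shows that $(t_{j+1},t_j)$ is a component and that the exponent at $t_j$ is $\al_j$, for every $j$.

For $j\ge2$ we set $\de_{j,n}=e^{-\ell_n\theta_{j,n}}$, where $\theta_{j,n}\to t_j$ is given by Proposition~\ref{prop:reflection}(ii). Then \eqref{eq:tower} follows from \eqref{eq:gamma}, Lemma~\ref{lem:center} and Proposition~\ref{prop:profile}. The radius $\sqrt{\de_{j,n}\de_{j+1,n}}$ corresponds in the limit to the midpoint of $(t_{j+1},t_j)$. Hence
\[
\ka(\ell_n)\mu_n(A_{j,n})\to2\pi\big(\sigma(t_j^-)-\sigma(t_j^+)\big)=4\pi\al_jt_j^{-q},
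\]
which is \eqref{eq:masses}.

\smallskip
\textit{Claim~4. The expansion \eqref{eq:sing} holds.}

Let $y_k\to a$, $y_k\ne a$. We choose $n_k\to\infty$ so fast that $s_k:=-\ln|y_k-x_{n_k}|$ satisfies
\[
\big|s_k+\ln|y_k-a|\big|\le1,\qquad\ell_{n_k}/s_k\to+\infty,\qquad|u_{n_k}(y_k)-u_*(y_k)|\le1/\ka(s_k).
\]
We apply Proposition~\ref{prop:reflection} to $u_{n_k}$ and $s_k$. By Proposition~\ref{prop:density}(i) and (iii),
\[
ct^{-q}\le\sigma(t)\le Ct^{-q}\qquad\mbox{for all }t>0.
\]
Hence $\sigma$ is not constant near $+\infty$, and all components of $\{\zeta<\varphi\}$ are bounded.

Suppose that there is such a component. By Proposition~\ref{prop:reflection}(i), its right endpoint is the left endpoint of another component, and so on indefinitely. The exponents $\al^{(i)}\in(0,2]$ at the successive right endpoints satisfy $\al^{(i)}=\Phi(\al^{(i+1)})$. By Proposition~\ref{prop:rec} they increase to a fixed point of $\Phi$ in $(0,2]$, which does not exist.

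Therefore $\zeta\equiv\varphi$, and in particular $\zeta(1)=0$. By \eqref{eq:circle}, $u_*(y_k)=Y(s_k)+o(s_k/\ka(s_k))$ along a subsequence. Since the sequence $y_k$ was arbitrary, \eqref{eq:sing} follows from Lemma~\ref{lem:scale}(iv).
\end{proof}

\section{Singular solutions, Morse index and the proof of Theorems~\ref{thm:sing}--\ref{thm:morse}}
\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
By Theorem~\ref{thm:main}, it suffices to find a solution with $\|u\|_\infty=\ga$ for every $\ga>0$. The limit $u_*$ is then positive, being superharmonic, nonnegative and nontrivial.

Let $\mathcal G$ be the inverse of the Dirichlet Laplacian and let $\eta\in(0,1)$. The map
\[
v\mapsto\ga\,\frac{\mathcal G(f(v)+\eta)}{\|\mathcal G(f(v)+\eta)\|_\infty}
\]
is continuous and compact from $\{v\in C(\overline\Omega):0\le v\le\ga\}$ into itself. By Schauder's theorem it has a fixed point $u_\eta$, which satisfies $-\Delta u_\eta=\la_\eta(f(u_\eta)+\eta)$ and $\|u_\eta\|_\infty=\ga$. Testing with the first eigenfunction and using \eqref{f1}, we get $\la_\eta\le C$. As $\eta\to0$, a subsequence converges to a solution of $-\Delta u=\la f(u)$ with $u\ge0$ and $\|u\|_\infty=\ga$. Necessarily $\la>0$ and $u>0$.
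\end{proof}

\begin{rmk}
\label{rmk:annulus}
In an annulus the same argument can be carried out among radial functions. It gives an unbounded sequence of radial solutions. A radial function cannot have an isolated singular point in an annulus, so alternative {\rm(A)} occurs.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:morse}]
Let $\|u_n\|_\infty\to+\infty$ and $k\in\mathbb N$. It suffices to find, along a subsequence, $k+1$ functions with disjoint supports on which the form $\int|\nabla\psi|^2-\la_nf'(u_n)\psi^2$ is negative.

Suppose first that $M_n$ is bounded, so that (B) holds. For $T>0$ let
\[
\psi_T(y)=\min\big\{1,\big(2-T^{-1}\big|\ln|y|\big|\big)^+\big\}.
\]
Then $\int|\nabla\psi_T|^2=4\pi/T$, whereas $\int V_1^{\al_j}\psi_T^2\to4\pi\al_j>0$ as $T\to+\infty$. We fix $T$ such that the first integral is smaller than the second for all $j\le k+1$. By \eqref{eq:tower}, for $n$ large the functions $\psi_T((x-x_n)/\de_{j,n})$, $1\le j\le k+1$, have the required properties.

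Suppose now that $M_n\to+\infty$, and let $\bar\mu$ be a weak limit of $\mu_n/M_n$ on $\overline\Omega$. By Lemma~\ref{lem:global}, $\bar\mu(\overline{\Omega_d})>0$. We divide the inequality of Lemma~\ref{lem:poho} by $M_n^2$ and use $F\le Cf$. For $a\in\overline{\Omega_d}$ and almost every $r\le R$ we obtain
\[
\bar\mu(B_r(a))^2\le C\Big(\int_{|z-a|\ge r}\frac r{|z-a|}\,d\bar\mu(z)+r\Big).
\]
The right hand side tends to $0$ with $r$. Thus $\bar\mu$ has no atoms in $\overline{\Omega_d}$, and its support contains infinitely many points of $\Omega$. We take functions $\psi_i\in C_c^\infty(\Omega)$, $1\le i\le k+1$, with disjoint supports, each equal to $1$ near one of these points. Since $f'\ge f-C$, we have $\la_n\int f'(u_n)\psi_i^2\to+\infty$. This proves the first assertion.

Finally, let $f(0)>0$. Let $\calC$ be the component of $(0,0)$ in the set of solutions to $u=\la\mathcal G(f(u^+))$ in $[0,+\infty)\times C(\overline\Omega)$. The right hand side is a compact map which vanishes for $\la=0$, so $\calC$ is unbounded by Rabinowitz's theorem \cite{Rabinowitz}. Since $\la$ is bounded on $\calC$, the norm $\|u\|_\infty$ is unbounded on $\calC$.

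Suppose that, for some $N>0$, all points of $\calC$ with $\|u\|_\infty\ge N$ are nondegenerate. Let $k$ bound the Morse index on $\calC\cap\{\|u\|_\infty\le N\}$. The index is locally constant near nondegenerate solutions. Hence the set of points of $\calC$ with index larger than $k$ is open and closed in $\calC$. It is nonempty by the first assertion, and it does not contain $(0,0)$. This contradicts the connectedness of $\calC$.
\end{proof}

\section{Appendix}
Here we prove the global bounds stated in Section~\ref{sec:setting}. We use the following consequence of the method of moving planes and the Kelvin transform, see \cite{FLN} and, for this formulation, \cite[Proposition~2.1]{MMT}. There is $d>0$, depending only on $\Omega$, such that for every nonnegative nondecreasing $f\in C^1$, every solution to \eqref{eq:pb} is increasing along the inner normal segments of length $2d$ issuing from $\partial\Omega$. We take $d$ so small that normal coordinates are regular on these segments.

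\begin{proof}[Proof of Lemma~\ref{lem:global}]
The function $f(u)$ is nondecreasing along the normal segments. Hence $\mu(\Omega\setminus\Omega_d)\le C\mu(\Omega_d\setminus\Omega_{2d})$, and $M\le C\mu(\Omega_d)$. If $x\in\Omega\setminus\Omega_d$, then $u(x)$ is at most the mean of $u$ over a segment of length $d$. The integral of the Green's function over such a segment is bounded uniformly with respect to the pole, so $u(x)\le CM$.

Let $\Lambda_1$ and $\psi_1>0$ be the first Dirichlet eigenvalue and eigenfunction of $\Omega$. Then
\[
\Lambda_1\int_\Omega u\psi_1=\la\int_\Omega f(u)\psi_1.
\]
By \eqref{f1}, $\la\le C$. If $\la\ge\la'$, then $\Lambda_1t\le\frac12\la f(t)+C(\la')$ for all $t\ge0$. Hence $\int\psi_1\,d\mu$ is bounded, and so are $\mu(\Omega_d)$ and $M$.

If $\Omega$ is simply connected, we use a conformal map and the Pohozaev identity, as in \cite{Battaglia}. Let $\Psi:B_1\to\Omega$ be conformal. The function $J=|\Psi'|^2$ is smooth and positive in $\overline{B_1}$, and $v=u\circ\Psi$ solves $-\Delta v=\la Jf(v)$. Since $F\le Cf$,
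\[
\frac{M^2}{4\pi}=\frac1{4\pi}\Big(\int_{\partial B_1}|\nabla v|\Big)^2\le\frac12\int_{\partial B_1}|\nabla v|^2=\la\int_{B_1}(2J+x\cdot\nabla J)F(v)\le CM.
\]
Hence $M\le C$.
\end{proof}

\end{document}
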